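\documentclass[12pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,mathrsfs,dsfont}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bR}{\mathbf{R}}
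\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\bbone}{\mathds{1}}
\newcommand{\keep}{\mathrm{keep}}
\newcommand{\defn}[1]{\emph{#1}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\oHom}{\overline{Hom}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Form}{Form}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\uPerm}{\underline{Perm}}

\title[Embedding into discrete categories]{Every pre-Tannakian category in positive characteristic embeds into a discrete one}
\author{Claude}
\date{Autonomous unpublished manuscript}

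\begin{document}

\begin{abstract}
A pre-Tannakian category is \defn{discrete} if each of its objects is a subquotient of an \'etale algebra. Harman and Snowden showed that such categories come from oligomorphic groups. We prove that every pre-Tannakian category over an algebraically closed field of positive characteristic is a tensor subcategory of a discrete one. In fact, one oligomorphic group with one measure accounts for all finitely generated categories, including the Verlinde categories. The discrete categories we obtain are in general not Frobenius exact, and we show that this cannot be avoided.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

A \defn{pre-Tannakian category} over a field $k$ is a $k$-linear rigid abelian symmetric tensor category with objects of finite length, finite dimensional $\Hom$ spaces, and $\End(\bbone)=k$. The basic problem in the subject is to find all of them. In characteristic $p$, two largely separate bodies of work address this problem.

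The first concerns categories of moderate growth. Deligne's theorem \cite{Deligne} that these come from supergroups fails in characteristic $p$, because of the Verlinde categories $\Ver_{p^n}$ \cite{Ostrik, BE, BEO, Cou2}. Benson, Etingof and Ostrik conjectured that every category of moderate growth fibers over the union of the Verlinde categories. This has been proved for Frobenius exact categories \cite{CEO} and, recently, for finite ones \cite{CF, OAI}.

The second concerns permutation groups. A permutation group $(G,\Omega)$ is \defn{oligomorphic} if it has finitely many orbits on each $\Omega^n$. From such a group and a measure $\mu$, Harman and Snowden \cite{repst} built a rigid tensor category $\uPerm(G;\mu)$ of ``permutation modules.'' A \defn{weak abelian envelope} of it is a pre-Tannakian category $\cD$ with a fully faithful tensor functor $\uPerm(G;\mu) \to \cD$ such that every object of $\cD$ is a subquotient of a permutation module. Permutation modules are \defn{\'etale algebras}, i.e., commutative algebras with perfect trace form. Harman and Snowden call a pre-Tannakian category \defn{discrete} if every object is a subquotient of an \'etale algebra. Their theorem in \cite{discrete} is that, over an algebraically closed field, each discrete category is a weak abelian envelope of some $\uPerm(G;\mu)$, with $G$ pro-oligomorphic.

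Discrete categories were introduced as analogs of finite groups, and so as a rather special class. To reach the remaining categories in characteristic~0, it is proposed in \cite{discrete} to use an algebraic analog of oligomorphic groups. No proposal is made in characteristic $p$, where the Verlinde categories appear to be unrelated to permutation groups: for instance, the only \'etale algebras in $\Ver_p$ are products of copies of $\bbone$. We show here that ordinary oligomorphic groups nevertheless account for every pre-Tannakian category in characteristic $p$.

\subsection{The main theorem}

Throughout the paper, $k$ is an algebraically closed field of characteristic $p>0$, and pre-Tannakian categories are essentially small.

\begin{definition}
An \defn{embedding} of pre-Tannakian categories is an exact and fully faithful tensor functor whose essential image is closed under subquotients.
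\end{definition}

Thus an embedding identifies its source with a tensor subcategory of its target. Our main result is the following.

\begin{theorem} \label{mainthm}
Every pre-Tannakian category over $k$ embeds into a discrete one.
\end{theorem}

There is no hypothesis on growth, on projective objects, or on the Frobenius functor. For finitely generated categories we can say more. Let $\fS$ be the infinite symmetric group, and let $G=\Aut(\bR,<) \wr \fS$ be the symmetry group of a countable disjoint union of ordered lines.

\begin{theorem} \label{mainthm2}
There is an $\bF_p$-valued measure $\mu$ for $G$ such that every finitely generated pre-Tannakian category over $k$ embeds into a weak abelian envelope of $\uPerm(G;\mu)$.
\end{theorem}

So $\Ver_{p^n}$, the representation category of any algebraic supergroup, and every other finitely generated category can be assembled from subquotients of the permutation modules of one fixed group. It follows that any property of discrete categories that passes to tensor subcategories holds for all pre-Tannakian categories over $k$. It also follows that the theorem of \cite{discrete} leaves a great deal undetermined, as the choice of envelope can encode an arbitrary finitely generated category. In particular, $\uPerm(G;\mu)$ has infinitely many inequivalent weak abelian envelopes (Corollary~\ref{cor:many}). This gives a negative answer, in characteristic $p$, to the first problem in \cite[\S 1.5]{discrete}.

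\subsection{The Frobenius functor} \label{ss:intro-frob}

There is a reason to doubt Theorem~\ref{mainthm} that is specific to characteristic $p$. \'Etale algebras are fixed by the Frobenius functor $\Fr$, and so one expects $\Fr$ to permute their composition factors. When $\Fr$ is exact, this is what happens.

\begin{theorem} \label{mainthm3}
Let $\cD$ be a discrete pre-Tannakian category over $k$ that is Frobenius exact. Then $\Fr$ takes values in $\cD \boxtimes \bbone \subset \cD \boxtimes \Ver_p$, and it permutes the simple objects of $\cD$ with finite orbits.
\end{theorem}

Hence neither $\Rep(\mathbf{G}_m)$ nor $\Ver_p$ (for $p \ge 5$) embeds into a Frobenius exact discrete category. This rules out a proof of Theorem~\ref{mainthm} that takes place inside an ultraproduct of representation categories, or inside a category that maps to a semi-simple one. We know of no earlier example of a discrete category that fails to be Frobenius exact.

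\subsection{Overview of the proof}

Let $X$ be an object of a pre-Tannakian category $\cC$. We adjoin to $\cC$ an \'etale algebra $A$, an object $K$ modeled on the standard representation of $\GL_N$, and two universal maps
\begin{displaymath}
X \longleftarrow K \longrightarrow A.
\end{displaymath}
This is easy to do in a rigid triangulated category $\cT$ (\S \ref{s:ambient}). The difficulty is to find a t-structure on $\cT$, compatible with the tensor product, for which the first map is surjective and the second is injective.

To do this, we give $\cC$ weight~0, $K$ weight~2, and $A$ weight~3, and we arrange for the basic maps that lower the weight to be surjective. In \S \ref{s:diagram} we describe morphisms in $\cT$ by diagrams, and factor each diagram into a weight-lowering part and a primitive part. This yields standard objects (\S \ref{s:standard}), from which we build the t-structure (\S \ref{s:tstruct}). The theorems are deduced in \S \ref{s:main} and \S \ref{s:frob}.

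Two features of the argument deal with the modular representation theory of symmetric groups. First, we take $A$ to be a sum of many copies of the basic algebra of the Delannoy category, and we map $K$ to a summand built from an object whose tensor powers have no invariants. As a result, diagrams have no automorphisms. Second, the strata of $\cT$ have infinite global dimension and $\cC$ need not have projectives, so we construct the simple objects directly instead of appealing to highest weight theory.

\subsection{Relation to other work}

Our factorization of diagrams is modeled on the triangular categories of Sam and Snowden \cite{SS}. The use of such a structure to produce an abelian tensor category goes through Ringel duality \cite{BS} in the work of Flake and Gruber \cite{FG}, and in the construction of the abelian second Delannoy category by Coulembier and Snowden \cite{CS}. The latter paper also exhibits an oligomorphic tensor category with two local abelian envelopes, one of which is fully faithful. Our simple objects are versions of the intermediate extensions of \cite{BBD}. The use of ultraproducts for interpolation in characteristic $p$ is due to Deligne and Harman \cite{Harman}, and wreath products were interpolated by Mori \cite{Mori}. The idea of controlling a generic structure by numerical weights is borrowed from Hrushovski \cite{Hrushovski}.

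\subsection{Remaining problems}

We mention two questions that our methods do not settle.
\begin{enumerate}
\item Does every Frobenius exact category satisfying the conclusion of Theorem~\ref{mainthm3} embed into a Frobenius exact discrete category?
\item Is every semi-simple category satisfying that conclusion already discrete?
\end{enumerate}

\subsection{Notation}

The following symbols are used throughout.
\begin{description}[align=right,labelwidth=2.5cm,leftmargin=!]
\item[ $\bF$ ] the prime field $\bF_p$; vector spaces are tensored over $\bF$
\item[ $\bbone$ ] the unit object of a tensor category
\item[ $\cE$, $\Lambda$ ] the Delannoy category and its simple object $L_{\bullet}$
\item[ $\cS_m$ ] the stratum of weight $m$
\item[ $\cT$, $\cT_m$ ] the triangulated category, and its part of weight at most $m$
\item[ $T(w)$, $\Delta(w)$ ] the object and the standard object attached to a word $w$
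\item[ $\Hom^i(Y,Y')$ ] the group $\Hom(Y,Y'[i])$
\end{description}

\section{The triangulated category} \label{s:ambient}

From here through \S \ref{s:tstruct}, we fix a pre-Tannakian category $\cC$ over $k$ and an object $X$ of $\cC$.

\subsection{Polynomial functors} \label{ss:poly}

For an object $U$ of a rigid abelian tensor category, put $\Gamma^a U=(U^{\otimes a})^{\fS_a}$. Given a finite set $I$ and $\alpha \in \bN^I$, put $\Gamma^{\alpha} U=\bigotimes_{u \in I} \Gamma^{\alpha_u} U$ and $|\alpha|=\sum \alpha_u$. We define $\Sym^{\alpha}$ in the same way, so that $(\Gamma^{\alpha} U)^{\vee}=\Sym^{\alpha}(U^{\vee})$.

Let $\Pol=\bigoplus_a \Pol_a$ be the category of strict polynomial functors over $\bF$. We need the following facts; see \cite[\S\S 2--3]{FS} and \cite{Donkin}.
\begin{itemize}
\item $\Pol_a$ is the category of modules over a Schur algebra, which is a split finite dimensional algebra of finite global dimension.
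\item The $\Gamma^{\alpha}$ are projective generators of $\Pol$, and $\Hom(\Gamma^{\alpha},M)$ is the $\alpha$-weight space of $M(\bF^I)$.
\item For $N \ge a$, evaluation $\Pol_a \to \Rep(\GL_N)$ preserves all $\Ext$ groups.
\end{itemize}
The morphisms between the $\Gamma^{\alpha}$ are those induced by maps of Young permutation modules. Thus $\Gamma^{\alpha} \mapsto \Gamma^{\alpha} X$ is a tensor functor from the projective objects of $\Pol$ to $\cC$.

\subsection{The Delannoy category}

Let $\cE$ be the Delannoy category over $\bF$, which is attached to $\Aut(\bR,<)$ and the Euler characteristic measure. We use the following results of \cite{line}. The category $\cE$ is semi-simple and pre-Tannakian. Its simple objects $L_{\lambda}$ are absolutely simple, and are indexed by strings $\lambda$ in the letters $\bullet$ and $\circ$. The Schwartz space $\sC(\bR)$ is an \'etale algebra, and is isomorphic to $\bbone \oplus L_{\bullet} \oplus L_{\circ}$.

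Put $\Lambda=L_{\bullet}$. We call an object of $\cE$ \defn{positive} if it is a sum of objects $L_{\lambda}$ with $\lambda$ a non-empty string of $\bullet$'s. By the tensor product rule \cite[\S 7]{line}, a tensor product of positive objects is positive. In particular, $\Gamma^{\gamma} \Lambda$ is positive for $\gamma \ne 0$. A positive object has no non-zero map to $\bbone$.

\subsection{Strata} \label{ss:strata}

Let $\cE_n$ be the category of $\fS_n$-equivariant objects in $\cE^{\boxtimes n}$. It is a direct sum of categories of the form $\Rep(\prod \fS_{n_i})$, one for each multiset of $n$ simple objects of $\cE$. Define
\begin{displaymath}
\cS_m = \bigoplus_{2a+2b+3n=m} \Pol_a \boxtimes \Pol_b \boxtimes \cE_n.
\end{displaymath}
Fixing $a$, $b$, and the multiset singles out a summand of $\cS_m$, which we call a \defn{component}. Each component is the module category of a split finite dimensional $\bF$-algebra. There is a duality $W \mapsto W^{\vee}$ on $\cS_m$, which dualizes all three factors and exchanges the first two.

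An object of $\cS_m$ is \defn{free} if it is a sum of objects
\begin{displaymath}
\Gamma^{\alpha} \boxtimes \Gamma^{\beta} \boxtimes \Ind_1^{\fS_n}(L_1 \boxtimes \cdots \boxtimes L_n)
\end{displaymath}
with the $L_i$ simple, and \defn{cofree} if its dual is free. Every object of a component is a quotient of a free object of that component. The following lemma will let us reduce many statements to the free case.

\begin{lemma} \label{lem:shift}
Let $(h^i)_{i \in \bZ}$ be a contravariant $\delta$-functor on a component of $\cS_m$ such that, for each $W$, we have $h^i(W)=0$ for $i \ll 0$. Let $n \le \infty$. If $h^i$ vanishes on free objects for all $i<n$, then $h^i=0$ for all $i<n$. The same holds for covariant functors and cofree objects.
\end{lemma}

\begin{proof}
The component has finitely many simple objects. So if some $h^i$ is non-zero, there is a least such $i$. This $h^i$ is left exact, and is therefore non-zero on a free object.
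\end{proof}

\subsection{An ultraproduct}

Put $\cH_N=\Rep(\GL_N) \boxtimes \cE_N$, a rigid abelian tensor category over $\bF$. We call the elements of $\{1,\ldots,N\}$ \defn{sites}. For $L \in \cE$ and a site $x$, write $L_x$ for the object of $\cE^{\boxtimes N}$ having $L$ at $x$ and $\bbone$ elsewhere. Let $A_L=\bigoplus_x L_x \in \cE_N$, and let $K$ be the standard representation of $\GL_N$.

Let $\cH$ be the ultraproduct of the $\cH_N$ along a non-principal ultrafilter. This is a rigid abelian tensor category, and $\End(\bbone)=\bF$ because $\bF$ is finite. Its $\Ext$ groups are the ultraproducts of those of the $\cH_N$, since Yoneda extensions and their equivalences are given by diagrams of bounded size. We use $K$ and $A_L$ also for the corresponding objects of $\cH$. Put $R=\Ext^*_{\cH}(\bbone,\bbone)$; then $R^0=\bF$.

There are exact functors $\cS_m \to \cH$, written $W \mapsto \widetilde{W}$, given at level $N$ by
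\begin{displaymath}
M \boxtimes M' \boxtimes Y \mapsto M(K) \otimes M'(K^{\vee}) \otimes \Ind_{\fS_n \times \fS_{N-n}}^{\fS_N}(Y \boxtimes \bbone).
\end{displaymath}
They commute with duality. By Mackey's formula, a tensor product of two objects of the form $\widetilde{W}$ is a finite direct sum of such objects.

\subsection{The universal maps}

For a rigid abelian tensor category $\cA$, or for $\cA=\Pol$, let $\bD(\cA)$ be the ind-completion of the bounded derived $\infty$-category of $\cA$. It is stable, presentable, and symmetric monoidal. We use only standard facts about such categories, their tensor products, and modules over commutative algebras in them; see \cite{Lurie} and \cite[\S I.3]{NS}. Put
\begin{displaymath}
\cU=\bD(\cH) \otimes_{\bF} \bD(\cC).
\end{displaymath}
For $Y \in \cH$ and $Z \in \cC$, the object $Y \boxtimes Z$ is compact and rigid, and we have the K\"unneth formula
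\begin{displaymath}
\Hom^*_{\cU}(Y \boxtimes Z, Y' \boxtimes Z') = \Ext^*_{\cH}(Y,Y') \otimes \Ext^*_{\cC}(Z,Z').
\end{displaymath}

We now define two commutative algebras in $\cU$. The first is the symmetric algebra
\begin{displaymath}
B_1=\Sym(K \otimes A_{\Lambda}^{\vee}),
\end{displaymath}
formed degree by degree in the abelian category $\cH$. At level $N$ it is $\bigotimes_x \Sym(K \otimes \Lambda^{\vee}_x)$. Over $B_1$ there is a tautological map $K \to A_{\Lambda}$, whose components we denote by $i_x \colon K \to \Lambda_x$.

The second algebra plays the role of $\Sym(K \otimes X^{\vee})$. Since each $\Pol_a$ has finite global dimension, the tensor functor $\Gamma^{\alpha} \mapsto \Gamma^{\alpha} X$ extends to a cocontinuous symmetric monoidal functor $\bD(\Pol) \otimes_{\bF} \bD(\cC) \to \bD(\cC)$ that is the identity on $\bD(\cC)$. Its right adjoint takes $\bbone$ to a commutative algebra $B_2'$, with
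\begin{equation} \label{eq:B2}
\Hom^*(\Gamma^{\kappa} \boxtimes Z, B'_2) = \Ext^*_{\cC}(\Gamma^{\kappa} X \otimes Z, \bbone).
\end{equation}
Let $B_2$ be the image of $B_2'$ in $\cU$ under evaluation at $K$. By \eqref{eq:B2}, the identity of $\Gamma^{\kappa} X$ gives a map of free $B_2$-modules $q_{\kappa} \colon \Gamma^{\kappa} K \to \Gamma^{\kappa} X$. These maps are compatible with tensor products.

Put $B=B_1 \otimes B_2$. From now on we work in the homotopy category of $B$-modules in $\cU$, and we denote the free module on an object of $\cH$ or $\cC$ by the same symbol as the object.

\begin{lemma} \label{lem:kunneth}
Let $Y$ be an object of $\cH$ that comes from the categories $\cE_N$, let $Z \in \cC$, and put $Y'=\Gamma^{\beta} K^{\vee} \otimes Y$. Composition with the maps
\begin{displaymath}
\Gamma^{\alpha} K \to \Gamma^{\alpha-\kappa} K \otimes \Gamma^{\kappa} K \xrightarrow{1 \otimes q_{\kappa}} \Gamma^{\alpha-\kappa} K \otimes \Gamma^{\kappa} X
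\end{displaymath}
gives an isomorphism
\begin{displaymath}
\bigoplus_{\kappa \le \alpha} \Ext^*_{\cH}(\Gamma^{\alpha-\kappa} K \otimes Y', B_1) \otimes \Ext^*_{\cC}(\Gamma^{\kappa} X \otimes Z, \bbone) \to \Hom^*(\Gamma^{\alpha} K \otimes Y' \otimes Z, \bbone).
\end{displaymath}
\end{lemma}

\begin{proof}
Put $M=\Sym^{\beta} K \otimes B_1$, which is a sum of objects that are polynomial in $K$. Let $Q$ be any object of $\bD(\Pol) \otimes_{\bF} \bD(\cC)$, with image $Q(K)$ in $\cU$. Comultiplication gives a map
\begin{displaymath}
\bigoplus_{\kappa} \Ext^*_{\cH}(\Gamma^{\alpha-\kappa} K \otimes Y, M) \otimes \Hom^*(\Gamma^{\kappa} \boxtimes Z, Q) \to \Hom^*_{\cU}((\Gamma^{\alpha} K \otimes Y) \boxtimes Z, M \otimes Q(K)).
\end{displaymath}
Suppose that $Q$ is the external product of a polynomial functor and an object of $\cC$. By \S \ref{ss:poly} and the K\"unneth formula, the map is then the decomposition of a weight space of a tensor product, and so it is an isomorphism. Both sides are homological in $Q$ and commute with direct sums, so the map is an isomorphism for all $Q$. Take $Q=B_2'$.
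\end{proof}

\begin{definition}
For $W \in \cS_m$ and $Z \in \cC$, let $T(W,Z)$ be the free $B$-module on $\widetilde{W} \boxtimes Z$. Let $\cT$ be the triangulated subcategory generated by these objects. Let $\cT_m$ be the one generated by those with $W \in \cS_{m'}$ for some $m' \le m$; thus $\cT_{-1}=0$.
\end{definition}

The category $\cT$ is closed under tensor products and duals, and so it is a rigid tensor triangulated category. Each $\cT_m$ is closed under duals. The object $T(W,Z)$ takes short exact sequences in either variable to triangles.

\begin{corollary} \label{cor:bounded}
For $Y,Y' \in \cT$, we have $\Hom^i(Y,Y')=0$ for $i \ll 0$.
\end{corollary}

\begin{proof}
We may assume $Y'=\bbone$ and $Y=T(W,Z)$ with $W$ simple. Then $W$ is an external product. Resolve its two polynomial factors by finitely many projectives, and apply Lemma~\ref{lem:kunneth}.
\end{proof}

\section{Diagrams} \label{s:diagram}

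\subsection{Words}

We single out a class of objects of $\cT$ whose morphisms can be written down.

\begin{definition}
A \defn{word} $w$ consists of:
\begin{enumerate}
\item finite sets $I$, $J$, and $S$, whose elements are called \defn{colors};
\item vectors $\alpha \in \bN^I$ and $\beta \in \bN^J$;
\item for each $s \in S$, a \defn{multiplicity} $n_s \ge 1$ and a \defn{label} $L_s \in \cE$, where $L_s$ must be positive if $n_s>1$;
\item an object $Z \in \cC$, the \defn{coefficient}.
\end{enumerate}
We say that $w$ has $\alpha_u$ \defn{inputs} of color $u$, $\beta_v$ \defn{outputs} of color $v$, and $n_s$ \defn{points} of color $s$. Inputs and outputs have weight~2, and points have weight~3. The \defn{weight} $|w|$ is the sum of these weights.
\end{definition}

A \defn{placement} of $w$ is a family $(\Omega_s)_{s \in S}$ of disjoint sets of sites with $\# \Omega_s=n_s$. Put
\begin{displaymath}
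A(w)=\bigoplus_{(\Omega_s)} \bigotimes_{s \in S} \bigotimes_{x \in \Omega_s} (L_s)_x, \qquad
T(w)=\Gamma^{\alpha} K \otimes \Gamma^{\beta} K^{\vee} \otimes A(w) \otimes Z.
\end{displaymath}
Then $T(w)=T(W,Z)$ for an object $W$ of $\cS_{|w|}$. We call $w$ \defn{basic} if all multiplicities are~1 and all labels are simple. The objects $T(W,Z)$ with $W$ free are the sums of the $T(w)$ with $w$ basic of coefficient $Z$.

\subsection{Multilinear forms}

Let $w_1, \ldots, w_r$ be words with disjoint sets of colors. We refer to $w_j$ as \defn{side} $j$. In this subsection, $I$, $J$, $S$, $\alpha$, and $\beta$ denote the data of all sides together, and $Z$ is the tensor product of the coefficients. Put
\begin{displaymath}
\Form(w_1, \ldots, w_r) = \Hom^*(T(w_1) \otimes \cdots \otimes T(w_r), \bbone).
\end{displaymath}

A \defn{block} is a pair $b=(S_b,\gamma_b) \ne (\varnothing,0)$, where $S_b \subset S$ has at most one color from each side and $\gamma_b \in \bN^I$, such that the space
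\begin{displaymath}
V_b=\Hom_{\cE} \Big( \bigotimes_{s \in S_b} L_s \otimes \Gamma^{\gamma_b} \Lambda, \bbone \Big)
\end{displaymath}
is non-zero. We think of $b$ as a collection of points and inputs. Since $V_b \ne 0$, \emph{every block contains a point whose label is not positive}, and such a point is the only one of its color.

A \defn{diagram} $\delta$ consists of a matrix $c \in \bN^{I \times J}$, a vector $\kappa \in \bN^I$, and a finite multiset of blocks, such that each $s \in S$ lies in exactly $n_s$ blocks, and
\begin{displaymath}
\beta_v=\sum_u c_{u,v}, \qquad \alpha_u=\sum_v c_{u,v}+\kappa_u+\sum_b \gamma_{b,u}.
\end{displaymath}
In other words, each output is \defn{joined} to an input, and each remaining input is either \defn{sent to $X$} or put in a block. By the above observation, no block is repeated. There are finitely many diagrams. Put
\begin{displaymath}
V_{\delta} = R \otimes \bigotimes_b V_b \otimes \Ext^*_{\cC}(\Gamma^{\kappa} X \otimes Z, \bbone).
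\end{displaymath}
This is a graded vector space, concentrated in non-negative degrees.

\begin{proposition} \label{prop:form}
We have $\Form(w_1, \ldots, w_r)=\bigoplus_{\delta} V_{\delta}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:kunneth}, it suffices to compute, for each $\kappa$ and for $N$ large, the groups
\begin{displaymath}
\Ext^i_{\cH_N}(\Gamma^{\alpha-\kappa} K \otimes A(w_1) \otimes \cdots \otimes A(w_r), \Sym^{\beta} K \otimes B_1).
\end{displaymath}
We use \S \ref{ss:poly} to replace $K$ by $\bF^I$ and pass to a weight space. The space $\Sym^{\beta}(\bF^I)$ has a basis of monomials, indexed by the matrices $c$ with column sums $\beta$. Since $\cE^{\boxtimes N}$ is semi-simple, the above group is $\rH^i(\fS_N,M)$, where
\begin{displaymath}
M = \bigoplus \bigotimes_x \Hom_{\cE}(L(x) \otimes \Gamma^{\gamma_x} \Lambda, \bbone).
\end{displaymath}
Here the sum is over a matrix $c$, a placement of each word, and a vector $\gamma_x \in \bN^I$ for each site $x$, subject to the total weight being $\alpha-\kappa$. The object $L(x)$ is the tensor product of the labels placed at $x$.

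A non-zero summand of $M$ amounts to a diagram together with an injection of its blocks into the set of sites. As the blocks are distinct, a diagram with $n$ blocks contributes $\bigotimes_b V_b \otimes \bF[\fS_N/\fS_{N-n}]$ to $M$. By Nakaoka's theorem \cite{Nakaoka}, restriction $\rH^i(\fS_N,\bF) \to \rH^i(\fS_{N-n},\bF)$ is an isomorphism for $N$ large. So, by Shapiro's lemma, the cup product $\rH^i(\fS_N,\bF) \otimes M^{\fS_N} \to \rH^i(\fS_N,M)$ is an isomorphism for $N$ large. The result follows.
\end{proof}

The proof gives a concrete description of the form attached to an element of $V_{\delta}$. It is the product of a class in $R$, a class in $\Ext^*_{\cC}$ composed with $q_{\kappa}$, and a morphism in $\cH$. The last factor is a sum over all ways of putting the blocks of $\delta$ at distinct sites. We filter $\Form(w_1, \ldots, w_r)$ by the number of blocks, so that terms with more blocks are the leading ones.

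\begin{definition}
A diagram is \defn{primitive at $j$} if the following conditions hold.
\begin{enumerate}[(P1)]
\item No input of side $j$ is sent to $X$ or joined to an output of side $j$.
\item Each block contains at most one item (input or point) from side $j$.
\item No block consists of a point of side $j$ alone, or of such a point and a single input.
\end{enumerate}
\end{definition}

When $r=2$, we call a diagram a \defn{matching} if $\kappa=0$, all joins are between the two sides, and each block consists of just two points. A matching is primitive at both sides.

\begin{lemma} \label{lem:weight}
Let $\delta$ be a diagram for $(w,v)$ that is primitive at~$1$. Then $|w| \le |v|$, and equality holds only if $\delta$ is a matching.
\end{lemma}

\begin{proof}
An output of $w$ is joined to an input of $v$. An input of $w$ is either joined to an output of $v$, or lies in a block with a point of $v$. A point of $w$ lies in a block with a point of $v$ or with at least two inputs of $v$. Thus each item of $w$ accounts for items of $v$ of at least its own weight, and by (P2) no item of $v$ is counted twice. Equality forces each item of $w$ to be paired with one item of the same weight, with nothing left over.
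\end{proof}

\subsection{Reductions}

We now describe the morphisms that lower the weight. Fix a word $w$. A \defn{piece} is a triple $e=(s,\gamma,t)$, where $s$ is an element of $S$ or the symbol $\varnothing$, $\gamma \in \bN^I$, and the \defn{type} $t$ is $0$, $1$, or $\keep$. The \defn{content} of $e$ consists of a point of color $s$ (if $s \ne \varnothing$) and the inputs counted by $\gamma$. Put $L_e=L_s \otimes \Gamma^{\gamma} \Lambda$, where $L_{\varnothing}=\bbone$. We impose two conditions:
\begin{itemize}
\item If $s=\varnothing$ then $|\gamma| \ge 2$.
\item If $t \in \{0,1\}$ then the space $V_e=\Hom_{\cE}(L_e \otimes \Lambda^{\otimes t}, \bbone)$ is non-zero.
\end{itemize}
A piece of type~0 or~1 therefore contains a point whose label is not positive.

\begin{definition}
A \defn{reduction} $d$ of $w$ consists of a matrix $c \in \bN^{I \times J}$ of joins, a vector $\kappa \in \bN^I$ of inputs sent to $X$, and a multiset of pieces, which together use each point of $w$ exactly once, and each input and output at most once. The \defn{reduced word} $w_d$ has:
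\begin{enumerate}
\item the inputs and outputs of $w$ not used by $d$;
\item an output of a new color for each piece of type~1;
\item a point with label $L_e$ for each kept piece $e$, where equal pieces give points of the same color;
\item coefficient $Z \otimes \Gamma^{\kappa} X \otimes \bigotimes_e V_e^*$, where $e$ runs over the pieces of types~0 and~1.
\end{enumerate}
\end{definition}

If a kept piece $e$ is repeated then $L_e$ is positive, and so $w_d$ is indeed a word. There are finitely many reductions. The \defn{trivial} reduction has $c=\kappa=0$ and pieces $(s,0,\keep)$, and it gives $w_d=w$. Every other reduction has $|w_d|<|w|$. This is where the choice of weights matters: two inputs weigh more than a point, and a point weighs more than an output.

We define a morphism $\phi_d \colon T(w) \to T(w_d)$ as follows.
\begin{enumerate}[(i)]
\item Use comultiplication to split off from $\Gamma^{\alpha} K$ and $\Gamma^{\beta} K^{\vee}$ the factors used by $d$.
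\item Apply $q_{\kappa}$, and the pairings $\Gamma^{c_{u,v}} K \otimes \Gamma^{c_{u,v}} K^{\vee} \to \bbone$ restricted from the tensor powers.
\item On the summand given by a placement of $w$, sum over all ways of putting the multiset of pieces at distinct sites compatibly with the placement. At the site $x$ of a piece $e=(s,\gamma,t)$, apply $\Gamma^{\gamma}(i_x) \colon \Gamma^{\gamma} K \to (\Gamma^{\gamma} \Lambda)_x$. This produces $(L_e)_x$.
\item If $t \in \{0,1\}$, continue with the tautological map $L_e \to V_e^* \otimes (\Lambda^{\vee})^{\otimes t}$. If $t=1$, finish with $i_x^{\vee} \colon \Lambda_x^{\vee} \to K^{\vee}$.
\end{enumerate}
Step (iii) does not depend on an ordering of equal pieces, since comultiplication is cocommutative. Apart from $q_{\kappa}$, this recipe is an $\fS_N$-equivariant map of free $B_1$-modules at each level $N$, and so it defines a morphism in $\cT$. If $d$ is trivial then $\phi_d$ is the identity.

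The following proposition is the combinatorial heart of the paper.

\begin{proposition} \label{prop:factor}
Let $w_1, \ldots, w_r$ be words, and fix a side $j$. Consider pairs $(d,\delta')$, where $d$ is a reduction of $w_j$, and $\delta'$ is a diagram for $(w_1, \ldots, (w_j)_d, \ldots, w_r)$ that is primitive at $j$.
\begin{enumerate}
\item There is a bijection $(d,\delta') \mapsto d \ast \delta'$ from the set of such pairs to the set of diagrams for $(w_1, \ldots, w_r)$. The diagram $d \ast \delta'$ is primitive at $j$ if and only if $d$ is trivial.
\item For $i \ne j$, the diagram $d \ast \delta'$ is primitive at $i$ if and only if $\delta'$ is.
\item The pull-back $\phi_d^*$ maps $V_{\delta'}$ isomorphically onto $V_{d \ast \delta'}$, modulo diagrams with fewer blocks than $d \ast \delta'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We obtain $d \ast \delta'$ from $\delta'$ as follows. Add the joins of $d$ and the inputs that $d$ sends to $X$. Replace each point of $(w_j)_d$ by the content of the corresponding kept piece. For each piece of type~0, add its content as a new block. For each piece of type~1, the new output is joined in $\delta'$ to an input of another side; remove this join, and form a new block from that input and the content of the piece.

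Conversely, let $\delta$ be a diagram for $(w_1, \ldots, w_r)$. Let $d$ contain the joins within side $j$, and the inputs of side $j$ that are sent to $X$. For each block of $\delta$ that contains a point of side $j$, or at least two inputs of side $j$, let $d$ contain a piece whose content is the part of the block from side $j$. This piece has type~0 if the rest of the block is empty, has type~1 if the rest is a single input, and is kept otherwise. Undoing the above operations gives a diagram $\delta'$ that is primitive at $j$. The two constructions are mutually inverse, and $d$ is trivial exactly when $\delta$ satisfies (P1)--(P3).

(b) Condition (P1) at $i$ is unaffected by passing from $\delta'$ to $d \ast \delta'$. A new block has no point and at most one input from side $i$. In an old block, the only possible change is that a point of side $j$ is replaced by a point and some inputs, or by two or more inputs. This affects neither (P2) nor (P3) at $i$.

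(c) An old block has the same space $V_b$ in $\delta'$ as in $d \ast \delta'$, because the colors of different sides are disjoint. A new block has space $V_e$, whose dual appears in the coefficient of $(w_j)_d$. We thus have a tautological isomorphism $V_{\delta'} \cong V_{d \ast \delta'}$.

Now use the description of forms that follows Proposition~\ref{prop:form}. The map $\phi_d^*$ is $R$-linear. Since $\delta'$ sends no input of side $j$ to $X$, the maps $q_{\kappa}$ occurring in $d$ and in $\delta'$ involve different colors, and together they give the one for $d \ast \delta'$. It remains to consider the factor in $\cH$.

Under the identification of morphisms with weight vectors, pull-back along comultiplication is multiplication in $\Sym(\bF^I \otimes \bF^J) \otimes \bigotimes_x \Sym(\bF^I \otimes \Lambda_x^{\vee})$. Thus the joins of $d$ and $\delta'$ are added. The sites of the kept pieces are those of the points of $(w_j)_d$, and at these sites we substitute the content of the piece for the point. A piece of type~0 or~1 can be at any site not used by another piece. If that site carries no block of $\delta'$ then the piece forms a new block there, together with the input joined to it when it has type~1. Otherwise, it merges into a block of $\delta'$. The terms in which nothing merges put the blocks of $d \ast \delta'$ at distinct sites in all possible ways, each once, and so they give the tautological isomorphism. All other terms have fewer blocks.
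\end{proof}

\section{Standard objects} \label{s:standard}

\subsection{Frames}

We abstract the conclusion of Proposition~\ref{prop:factor} as follows.

\begin{definition}
A \defn{frame} on $Y \in \cT$ is a choice of a graded subspace $P(w)$ of $\Hom^*(T(w),Y)$ for each word $w$, such that the map
\begin{displaymath}
\sum_d \phi_d^* \colon \bigoplus_d P(w_d) \to \Hom^*(T(w),Y)
\end{displaymath}
is an isomorphism for every $w$. The sum is over all reductions of $w$.
\end{definition}

For any word $v$, Proposition~\ref{prop:factor} gives a frame on $T(v)^{\vee}$, in which $P(w)$ is the sum of the spaces $V_{\delta} \subset \Form(w,v)$ with $\delta$ primitive at~1. By Lemma~\ref{lem:weight}, this $P(w)$ vanishes when $|w|>|v|$. These framed objects detect orthogonality:

\begin{lemma} \label{lem:detect}
Let $Y \in \cT$. If $\Hom^*(Y,T(v)^{\vee})=0$ for all words $v$ of weight at most $m$, then $\Hom^*(Y,\cT_m)=0$.
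\end{lemma}

\begin{proof}
Fix $Z \in \cC$ and $m' \le m$. The $\delta$-functor $W \mapsto \Hom^*(Y,T(W,Z))$ on $\cS_{m'}$ vanishes on cofree objects. By Corollary~\ref{cor:bounded} and Lemma~\ref{lem:shift}, it vanishes identically.
\end{proof}

\subsection{The construction}

The standard object of a word is obtained by killing its non-trivial reductions, one at a time.

\begin{proposition} \label{prop:standard}
For each word $w$, there is an object $\Delta(w)$ of $\cT_{|w|}$ and a morphism $\Delta(w) \to T(w)$ with the following properties.
\begin{enumerate}
\item The cone is an iterated extension of the objects $\Delta(w_d)$, one for each non-trivial reduction $d$.
\item For each framed object $Y$, the map $\Hom^*(T(w),Y) \to \Hom^*(\Delta(w),Y)$ is surjective, and its kernel is the sum of the spaces $\phi_d^* P(w_d)$ with $d$ non-trivial.
\item We have $\Hom^*(\Delta(w),\cT_{|w|-1})=0$.
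\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $|w|$. List the non-trivial reductions as $d_1, \ldots, d_n$, in such a way that the words $u_j=w_{d_j}$ have non-decreasing weight. Starting with $T_0=T(w)$, we construct triangles
\begin{displaymath}
T_j \to T_{j-1} \to \Delta(u_j) \to
\end{displaymath}
such that, for each framed $Y$, the map $\Hom^*(T(w),Y) \to \Hom^*(T_j,Y)$ is surjective with kernel $\bigoplus_{i \le j} \phi_{d_i}^* P(u_i)$.

Suppose that $T_{j-1}$ has been constructed. For each framed $Y$, we have
\begin{equation} \label{eq:step}
\Hom^*(T_{j-1},Y) \cong P(w) \oplus \bigoplus_{i \ge j} P(u_i).
\end{equation}
This vanishes for $Y=T(v)^{\vee}$ with $|v|<|u_j|$. So $\Hom^*(T_{j-1},\cT_{|u_j|-1})=0$ by Lemma~\ref{lem:detect}. The cone of $\Delta(u_j) \to T(u_j)$ belongs to $\cT_{|u_j|-1}$, and therefore the composition of $T_{j-1} \to T(w)$ with $\phi_{d_j}$ lifts to a map $T_{j-1} \to \Delta(u_j)$. Let $T_j$ be its fiber. For framed $Y$, we have $\Hom^*(\Delta(u_j),Y) \cong P(u_j)$ by (b) for $u_j$, and the induced map to \eqref{eq:step} is the inclusion of this summand. The long exact sequence now shows that $T_j$ is as required.

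Put $\Delta(w)=T_n$. Then (a) and (b) hold, and (c) follows from (b) and Lemma~\ref{lem:detect}.
\end{proof}

\subsection{Forms on standard objects}

The next result is what will make the tensor product exact.

\begin{proposition} \label{prop:standard-form}
For any words $w_1, \ldots, w_r$, the space $\Hom^*(\Delta(w_1) \otimes \cdots \otimes \Delta(w_r), \bbone)$ is a quotient of $\Form(w_1, \ldots, w_r)$. In particular, it vanishes in negative degrees.
\end{proposition}

\begin{proof}
We prove the following statement by induction on $j$, for all words at once. The restriction map
\begin{displaymath}
\Form(w_1, \ldots, w_r) \to \Hom^*(\Delta(w_1) \otimes \cdots \otimes \Delta(w_j) \otimes T(w_{j+1}) \otimes \cdots \otimes T(w_r), \bbone)
\end{displaymath}
is surjective, and the associated graded of its kernel $N_j$ is the sum of those $V_{\delta}$ for which $\delta$ fails to be primitive at some $i \le j$. This is clear for $j=0$.

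Assume the statement for $j-1$. Let $Y$ be the dual of the tensor product of the $\Delta(w_i)$ with $i<j$ and the $T(w_i)$ with $i>j$. For any word $w$, we have
\begin{displaymath}
\Hom^*(T(w),Y) = \Form(w_1, \ldots, w, \ldots, w_r)/N_{j-1},
\end{displaymath}
where $w$ is in position $j$. Let $P(w)$ be the sum of the $V_{\delta}$ with $\delta$ primitive at $1, \ldots, j$; it injects into this quotient. By Proposition~\ref{prop:factor}, the leading terms of the spaces $\phi_d^* P(w_d)$ run exactly once through the diagrams that are primitive at $1, \ldots, j-1$. Thus $\bigoplus_d P(w_d)$ maps isomorphically onto a complement of $N_{j-1}$, and so $P$ is a frame on $Y$.

By Proposition~\ref{prop:standard}(b), the restriction map for $j$ is surjective, and $N_j$ is the direct sum of $N_{j-1}$ and the spaces $\phi_d^* P((w_j)_d)$ with $d$ non-trivial. The leading terms of the latter are the diagrams that are primitive at $1, \ldots, j-1$ but not at $j$. This completes the induction.
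\end{proof}

\section{The t-structure} \label{s:tstruct}

\subsection{The statement}

Write $\overline{\cT}_m$ for the Verdier quotient $\cT_m/\cT_{m-1}$, and $\oHom$ for morphisms in it.

\begin{theorem} \label{thm:tstruct}
Each $\cT_m$ has a bounded t-structure, with heart $\cD_m$, such that the following statements hold.
\begin{enumerate}
\item The category $\cD_m$ has objects of finite length, and is closed under duals.
\item Its simple objects are those of $\cD_{m-1}$, together with one object $\bL(W,Z)$ for each pair of simple objects $W \in \cS_m$ and $Z \in \cC$. The object $\bL(W,Z)$ is isomorphic to $T(W,Z)$ in $\overline{\cT}_m$, and its endomorphism ring is $k$.
\item We have $\Delta(w) \in \cT_m^{\le 0}$ for all words $w$ of weight at most $m$.
\end{enumerate}
\end{theorem}

We will use the following well-known criterion; see, e.g., \cite[Theorem~2.5]{Bonfert}. Suppose that a set of objects generates a triangulated category, that there are no maps of negative degree between its members, that there are no maps of degree zero between distinct members, and that each endomorphism ring is a division ring. Then the extension closure of the set is the heart of a bounded t-structure. This heart has objects of finite length, and the given objects are its simples. Such a set is called a \defn{simple-minded collection}.

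\subsection{Proof of Theorem~\ref{thm:tstruct}}

We use induction on $m$, starting from $\cT_{-1}=0$. So assume the theorem for $m-1$. We need four lemmas, in which $W$ and $W'$ are arbitrary objects of $\cS_m$, and $Z$ and $Z'$ are arbitrary objects of $\cC$.

\begin{lemma} \label{lem:t1}
Put $Y=T(W,Z)$. Then $\Hom^i(Y,M)=0$ for all $M \in \cD_{m-1}$ and $i<0$, and the functor $\Hom(Y,-)$ on $\cD_{m-1}$ is representable.
\end{lemma}

\begin{proof}
First suppose that $W$ is free, so that $Y$ is a sum of objects $T(w)$. Let $Y'$ be the sum of the cones of the maps $\Delta(w) \to T(w)$. By Proposition~\ref{prop:standard} and induction, we have $Y' \in \cT_{m-1}^{\le 0}$ and $\Hom^*(Y,M)=\Hom^*(Y',M)$. So the vanishing holds, and the functor is represented by $\rH^0(Y')$.

For general $W$, the vanishing follows from Corollary~\ref{cor:bounded} and Lemma~\ref{lem:shift}. It implies that $\Hom(T(W,Z),M)$ is left exact in $W$. A free presentation of $W$ therefore exhibits the functor as the kernel of a map of representable functors, and so it is represented by a cokernel.
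\end{proof}

Call $Y \in \cT_m$ \defn{left minimal} if $\Hom^i(Y,M)=0$ for all $M \in \cD_{m-1}$ and $i \le 0$. Call it \defn{right minimal} if its dual is left minimal, and \defn{minimal} if it is both.

\begin{lemma} \label{lem:t2}
There is a minimal object $\bL(W,Z)$ that is isomorphic to $T(W,Z)$ in $\overline{\cT}_m$.
\end{lemma}

\begin{proof}
Put $Y=T(W,Z)$. Let $Y \to Q$ be the universal map to an object of $\cD_{m-1}$, and let $Y'$ be its fiber. For $M \in \cD_{m-1}$, the map $\Hom^i(Q,M) \to \Hom^i(Y,M)$ is bijective for $i \le 0$, by Lemma~\ref{lem:t1}. It is injective for $i=1$: if $Y \to Q$ lifts to an extension of $Q$ by $M$, then universality splits that extension. Thus $Y'$ is left minimal. Dually, there is a map from $Y$ to a right minimal object $Y''$, with cone in $\cT_{m-1}$.

Let $M \in \cT_{m-1}$ now denote the cone of $Y' \to Y''$, and let $\bL$ be the fiber of $Y'' \to \tau^{\ge 0} M$. The octahedral axiom gives triangles
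\begin{displaymath}
(\tau^{\ge 0} M)[-1] \to \bL \to Y'' \to, \qquad Y' \to \bL \to \tau^{\le -1} M \to.
\end{displaymath}
The first shows that $\bL$ is right minimal, and the second that it is left minimal.
\end{proof}

\begin{lemma} \label{lem:t3}
If $Y$ is left minimal and $Y'$ is right minimal, then $\Hom^i(Y,Y') \to \oHom^i(Y,Y')$ is bijective for $i \le 0$.
\end{lemma}

\begin{proof}
Let $M \in \cT_{m-1}$. Every map $Y \to M$ factors through $\tau^{\le -1} M$, and we have $\Hom^j(\tau^{\le -1} M,Y')=0$ for $j \le 1$. A map that vanishes in the quotient factors through some such $M$, and so injectivity follows.

A morphism in the quotient has the form $s^{-1} f$, where $f \colon Y \to Y''$, and $s \colon Y'[i] \to Y''$ has cone $M \in \cT_{m-1}$. The composition $Y \to Y'' \to M$ factors through a map $g \colon Y \to \tau^{\le -1} M$. The map $\tau^{\le -1} M \to M$ lifts to a map $h \colon \tau^{\le -1} M \to Y''$, since the obstruction lies in $\Hom^{i+1}(\tau^{\le -1} M,Y')=0$. Now $f-hg$ factors through $s$, and $hg$ vanishes in the quotient. This proves surjectivity.
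\end{proof}

\begin{lemma} \label{lem:t4}
The group $\oHom^i(T(W,Z),T(W',Z'))$ vanishes for $i<0$. For $i=0$, the natural map to it from $\Hom_{\cS_m}(W,W') \otimes \Hom_{\cC}(Z,Z')$ is an isomorphism.
\end{lemma}

\begin{proof}
First suppose that $W$ is free and $W'$ is cofree. We may assume that $T(W,Z)=T(w)$ and $T(W',Z')=T(v)^{\vee}$ for basic words $w$ and $v$ of weight $m$. By Proposition~\ref{prop:standard}(a,c), the group in question is $\Hom^i(\Delta(w),T(v)^{\vee})$. By Proposition~\ref{prop:standard}(b) and Lemma~\ref{lem:weight}, this is the degree $i$ part of the sum of the $V_{\delta}$ over matchings $\delta$. It therefore vanishes for $i<0$.

A matching consists of two matrices of joins and a bijection between the two sets of points. The matrices index the monomial bases of the spaces of maps $\Gamma^{\alpha} \to \Sym^{\beta}$ in the two polynomial factors of $\cS_m$. The bijections, with their spaces $\bigotimes V_b$, give the maps in the factor $\cE_n$. Since $R^0=\bF$, the degree zero part is exactly $\Hom(W,W') \otimes \Hom(Z,Z')$.

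For arbitrary $W$ and $W'$, the groups vanish for $i \ll 0$, by Lemmas~\ref{lem:t2} and~\ref{lem:t3} and Corollary~\ref{cor:bounded}. Applying Lemma~\ref{lem:shift} in each variable gives the vanishing for $i<0$. Both sides of the map in degree zero are then left exact in $W$ and in $W'$, and so the general case follows from the one above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tstruct}]
Consider the simple objects of $\cD_{m-1}$ together with the objects $\bL(W,Z)$, where $W$ and $Z$ are simple. They generate $\cT_m$. By minimality, there are no maps of degree $\le 0$, in either direction, between an old object and a new one. The maps of degree $\le 0$ between new objects are given by Lemmas~\ref{lem:t3} and~\ref{lem:t4}. Since $\End(W)=\bF$ and $\End(Z)=k$, we have a simple-minded collection. This gives the t-structure and (b).

The object $\bL(W,Z)^{\vee}$ is minimal, and is isomorphic to $\bL(W^{\vee},Z^{\vee})$ in $\overline{\cT}_m$. By Lemma~\ref{lem:t3}, the two are isomorphic in $\cT_m$. This proves (a).

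Finally, let $w$ have weight $m$, and let $L$ be a simple object of $\cD_m$. We have $\Hom^i(\Delta(w),L)=\oHom^i(T(w),L)$, which vanishes for $i<0$ by Lemma~\ref{lem:t4}. Thus $\Delta(w) \in \cT_m^{\le 0}$. Words of smaller weight are covered by induction.
\end{proof}

\subsection{The tensor product}

The t-structures on the $\cT_m$ are compatible, and so they define a bounded t-structure on $\cT$. Let $\cD=\bigcup_m \cD_m$ be its heart. Duality exchanges $\cT^{\le 0}$ and $\cT^{\ge 0}$.

\begin{theorem} \label{thm:pretan}
The heart $\cD$ is closed under tensor products, and is a pre-Tannakian category over $k$. It contains all of the objects $T(W,Z)$.
\end{theorem}

\begin{proof}
Let $L=\bL(W,Z)$ be simple, with $W \in \cS_m$. Choose a basic word $w$ with $T(w)=T(W_0,Z)$, where $W_0$ lies in the component of $W$ and maps onto $W$. Put $\Delta_L=\Delta(w)$. By Lemma~\ref{lem:t4} there is a non-zero map $\Delta_L \to L$. It is surjective on $\rH^0$, and so we have a triangle
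\begin{displaymath}
Y_L \to \Delta_L \to L \to
\end{displaymath}
with $Y_L$ and $\Delta_L$ in $\cT^{\le 0}$.

We first show that $\Delta(w_1) \otimes \Delta(w_2) \in \cT^{\le 0}$ for any words $w_1$ and $w_2$. Let $Y$ be the dual of this object, and suppose that its lowest cohomology is in degree $i<0$. If $L$ is a simple subobject of $\rH^i(Y)$ then
\begin{displaymath}
\Hom^i(\Delta_L,Y)=\Hom(\rH^0(\Delta_L),\rH^i(Y)) \ne 0.
\end{displaymath}
This contradicts Proposition~\ref{prop:standard-form} with $r=3$. Thus $Y \in \cT^{\ge 0}$, as required.

We next treat simple objects. For $L=\bL(W,Z)$ as above, a composition factor of the cohomology of $\Delta_L$ or $Y_L$ either belongs to $\cD_{m-1}$, or is $\bL(W',Z)$ with $W'$ in the component of $W$. A component has finitely many simple objects. By induction on the weight, any two simple objects of $\cD$ therefore belong to a finite set $\Sigma$ of simple objects that is closed under passing from $L$ to these composition factors.

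Let $c \ge 0$ be minimal such that $L \otimes L' \in \cT^{\le c}$ for all $L,L' \in \Sigma$. For such $L$ and $L'$, the object $L \otimes L'$ is an iterated extension of
\begin{displaymath}
\Delta_L \otimes \Delta_{L'}, \qquad \Delta_L \otimes Y_{L'}[1], \qquad Y_L[1] \otimes L'.
\end{displaymath}
The first of these belongs to $\cT^{\le 0}$. The other two belong to $\cT^{\le c-1}$, since $\Delta_L$, $Y_L$, and $Y_{L'}$ are built from members of $\Sigma$ in non-positive degrees. By minimality, $c=0$. It follows that $\cD \otimes \cD \subset \cT^{\le 0}$. Dualizing, we find $\cD \otimes \cD \subset \cT^{\ge 0}$, and so $\cD$ is closed under tensor products.

The unit object is the simple object $\bL(\bF,\bbone)$ of $\cD_0$, and its endomorphism ring is $k$. Thus $\cD$ is a rigid abelian tensor category over $k$. Its objects have finite length and its simple objects have endomorphism ring $k$, so its $\Hom$ spaces are finite dimensional. Hence it is pre-Tannakian.

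Finally, if $W$ is free then $T(W,Z)$ is an iterated extension of standard objects, and so it belongs to $\cT^{\le 0}$. Applying Lemma~\ref{lem:shift} to $\Hom^*(T(-,Z),M)$ for $M \in \cD$, we obtain the same for all $W$. By duality, $T(W,Z) \in \cD$.
\end{proof}

\section{The main theorem} \label{s:main}

\subsection{Adjoining an \'etale algebra}

Put $A=A_{\sC(\bR)}$. At level $N$, this is a product of $N$ \'etale algebras, so it is \'etale in $\cH$. Tensor functors preserve \'etale algebras, and so $A$ is an \'etale algebra in the category $\cD$ of Theorem~\ref{thm:pretan}.

\begin{proposition} \label{prop:one-step}
The natural functor $\cC \to \cD$ is an embedding, and $X$ is a subquotient of $A$ in $\cD$.
\end{proposition}

\begin{proof}
The functor is $Z \mapsto T(\bF,Z)$, where $\bF \in \cS_0$. It is an exact tensor functor. By the case $m=0$ of Lemma~\ref{lem:t4} and Theorem~\ref{thm:tstruct}, it is fully faithful and takes simple objects to simple objects. By induction on length, its image is closed under subquotients.

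Let $w$ be the word with a single input and coefficient $\bbone$. Its only non-trivial reduction sends the input to $X$, and the reduced word has no non-trivial reductions. Proposition~\ref{prop:standard}(a) thus gives a triangle $\Delta(w) \to K \to X \to$. Since $\Delta(w) \in \cT^{\le 0}$, the map $K \to X$ is surjective in $\cD$.

Now let $w$ be the word with a single point, labeled $\Lambda^{\vee}$, and coefficient $\bbone$. Since $\Lambda$ is simple and non-trivial, the only non-trivial reduction consists of one piece $e$ of type~1, and $V_e=\bF$. The reduced word is a single output, which has no non-trivial reductions. As before, we obtain a surjection $A_{\Lambda^{\vee}} \to K^{\vee}$. Thus $K$ is a subobject of $A_{\Lambda}$, which is a summand of $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $\cC$ be given, and well-order its isomorphism classes as $(X_{\xi})$. We construct a transfinite chain of embeddings, starting with $\cC_0=\cC$. The category $\cC_{\xi+1}$ is obtained by applying Proposition~\ref{prop:one-step} to $\cC_{\xi}$ and $X_{\xi}$, and at limit stages we take the union. Embeddings preserve lengths and $\Hom$ spaces, so these unions are pre-Tannakian.

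In the union of the whole chain, every object of $\cC$ is a subquotient of an \'etale algebra. \'Etale algebras are self-dual, and are closed under sums and tensor products. Their subquotients therefore form a tensor subcategory. It is discrete, and it contains $\cC$.
\end{proof}

\subsection{The group and the measure}

Let $\Omega=\bR \times \{1,2,\ldots\}$, a disjoint union of ordered lines. Let $G$ be the group of permutations of $\Omega$ that carry lines to lines and preserve their orders. It is oligomorphic. For a set $\Sigma$ of lines, let $G_{\Sigma}$ be the subgroup supported on $\Sigma$. Write $G_n$ and $G_{>n}$ for the subgroups supported on the first $n$ lines and on the remaining ones.

\begin{lemma} \label{lem:open}
Every open subgroup $U$ of $G$ is conjugate to $U_0 \times G_{>n}$, for some $n$ and some open subgroup $U_0$ of $G_n$.
\end{lemma}

\begin{proof}
Since $U$ is open, it contains $G_{\Sigma}$ for some cofinite $\Sigma$. If $\Sigma$ and $\Sigma'$ are cofinite then $G_{\Sigma}$ and $G_{\Sigma'}$ generate $G_{\Sigma \cup \Sigma'}$. So there is a largest cofinite $\Sigma$ with $G_{\Sigma} \subset U$. It is stable under $U$, and the result follows.
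\end{proof}

\begin{proposition} \label{prop:measure}
There is an $\bF$-valued measure $\mu$ for $G$, and a fully faithful tensor functor $\Psi \colon \uPerm_{\bF}(G;\mu) \to \cH$, which takes the permutation module of $\Omega$ to $A$. The permutation module of any transitive $G$-set goes to an object $\widetilde{W}$, with $W \in \cE_n$ for some $n$.
\end{proposition}

\begin{proof}
A finitary $G_N$-set $Y$ restricts to a finitary $\Aut(\bR,<)^N$-set. Its Schwartz space $\sC(Y)$ is an $\fS_N$-equivariant object of $\cE^{\boxtimes N}$, and so it belongs to $\cE_N$. The space $\Hom(\sC(Y),\bbone)$ has a basis given by integration over the $G_N$-orbits.

For a finitary $G$-set $Y$, let $Y_N$ be the set of points fixed by $G_{>N}$. This construction preserves products and disjoint unions. If $Y=G/(U_0 \times G_{>n})$ and $N \ge n$, then $Y_N=G_N/(U_0 \times G_{N-n})$, where the second factor acts on the lines $n+1, \ldots, N$. This set is transitive. Let $\Psi(Y)$ be the object $(\sC(Y_N))_N$ of $\cH$. For the above transitive $Y$, we have $\Psi(Y)=\widetilde{W}$ with $W=\sC(G_n/U_0)$. By Lemma~\ref{lem:open}, this covers all transitive $G$-sets.

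A map of $G$-sets induces push-forward and pull-back maps on $\Psi$. These are compatible with composition, products, and disjoint unions. For transitive $Y$, the space $\Hom(\Psi(Y),\bbone)$ is one-dimensional, and is spanned by the push-forward to a point. Thus $\Psi$, as a functor to its full image, is a linearization in the sense of \cite[\S 7.1]{discrete}. By \cite[Theorem~9.9]{repst}, which is recalled there, every linearization is equivalent to $\uPerm(G;\mu)$ for a unique measure $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
Take $\mu$ as in Proposition~\ref{prop:measure}; it does not depend on $\cC$. Let $X$ be a generator of $\cC$, and construct $\cD$ from $\cC$ and $X$. By Theorem~\ref{thm:pretan}, the free $B$-modules on the objects $\Psi(Y)$ belong to $\cD$. By Lemma~\ref{lem:kunneth}, with $\alpha=\beta=0$, we have
\begin{displaymath}
\Hom_{\cD}(\Psi(Y),\bbone)=\Hom_{\cH}(\Psi(Y),B_1) \otimes k=\Hom_{\cH}(\Psi(Y),\bbone) \otimes k,
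\end{displaymath}
since $\GL_N$ acts trivially on $\Psi(Y)$. We thus have a fully faithful tensor functor $\uPerm_k(G;\mu) \to \cD$. The subquotients of the objects in its image form a weak abelian envelope. By Proposition~\ref{prop:one-step}, this envelope contains $X$, and so it contains $\cC$ as a tensor subcategory.
\end{proof}

\begin{corollary} \label{cor:many}
The category $\uPerm_k(G;\mu)$ has infinitely many inequivalent weak abelian envelopes.
\end{corollary}

\begin{proof}
In the envelope just constructed, the length of the permutation module of $\Omega$ is at least the length of $X$, which can be arbitrarily large.
\end{proof}

\section{The Frobenius functor} \label{s:frob}

We recall the definitions from \cite{EO}; see also \cite{Ostrik, Cou1}. Let $\cD$ be any pre-Tannakian category over $k$, and let $Y$ be an object. Let $\sigma$ be the cyclic permutation of $Y^{\otimes p}$, and put $\partial=1-\sigma$. For $1 \le i \le p-1$, define
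\begin{displaymath}
\Fr_i(Y) = \frac{\ker(\partial) \cap \im(\partial^{i-1})}{\ker(\partial) \cap \im(\partial^i)}.
\end{displaymath}
These are the components, along the simple objects of $\Ver_p$, of a semi-linear symmetric monoidal functor $\Fr \colon \cD \to \cD \boxtimes \Ver_p$. The component along $\bbone$ is $\Fr_1$. The category $\cD$ is \defn{Frobenius exact} if $\Fr$ is exact, and in that case $\Fr$ is faithful. The functors $\Fr_i$ commute with embeddings.

\begin{lemma} \label{lem:frob}
If $A$ is an \'etale algebra in $\cD$, then $\Fr_1(A) \cong A$, and $\Fr_i(A)=0$ for $i>1$.
\end{lemma}

\begin{proof}
By \cite[\S 6]{discrete}, the category of \'etale algebras in $\cD$ is opposite to the category of finitary sets for some group. Write $k[Y]$ for the algebra attached to such a set $Y$, and say $A=k[Y]$. We have $Y^p=Y \amalg Y'$, where the cyclic group $C=\langle \sigma \rangle$ fixes the diagonal $Y$ and acts freely on $Y'$. Thus $A^{\otimes p}=A \oplus k[Y']$, with $\partial=0$ on the first summand.

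Put $A'=k[Y']$ and $A''=k[Y'/C]$. Then $A'$ is faithfully flat over $A''$ by \cite[\S 2.5, \S 5.1]{discrete}, and $A' \otimes_{A''} A'=k[Y' \times C]$. On the latter object $C$ acts through its regular representation, and so $\ker(\partial)=\im(\partial^{p-1})$ there. By faithful flatness, the same equality holds on $A'$. Hence $A'$ contributes nothing to any $\Fr_i(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm3}]
Every object of $\cD$ is a subquotient of an \'etale algebra, and each $\Fr_i$ is exact. So Lemma~\ref{lem:frob} gives $\Fr_i=0$ for $i>1$, and $\Fr_1$ is faithful. Let $A$ be an \'etale algebra. The functor $\Fr_1$ carries a composition series of $A$ to a strict filtration of $\Fr_1(A) \cong A$ of the same length, which must again be a composition series. Thus $\Fr_1$ maps the finite set of composition factors of $A$ onto itself. Every simple object belongs to such a set, and the theorem follows.
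\end{proof}

\begin{corollary}
There are discrete pre-Tannakian categories over $k$ that are not Frobenius exact. Indeed, this is true of any discrete category containing $\Rep(\mathbf{G}_m)$, or containing $\Ver_p$ with $p \ge 5$.
\end{corollary}

\begin{proof}
Such categories exist by Theorem~\ref{mainthm}. The standard character $\chi$ of $\mathbf{G}_m$ satisfies $\Fr_1(\chi)=\chi^{\otimes p}$, so it has an infinite orbit. For $p \ge 5$, the Frobenius functor of $\Ver_p$ does not take values in $\Ver_p \boxtimes \bbone$ \cite{Ostrik}. Now apply Theorem~\ref{mainthm3}.
\end{proof}

\begin{thebibliography}{BEO}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne. Faisceaux pervers. \textit{Ast\'erisque} \textbf{100} (1982).

\bibitem[BE]{BE} D.~Benson, P.~Etingof. Symmetric tensor categories in characteristic~2. arXiv:1807.05549.

\bibitem[BEO]{BEO} D.~Benson, P.~Etingof, V.~Ostrik. New incompressible symmetric tensor categories in positive characteristic. arXiv:2003.10499.

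\bibitem[Bon]{Bonfert} L.~Bonfert. Derived projective covers and Koszul duality of simple-minded and silting collections. arXiv:2309.00554.

\bibitem[BS]{BS} J.~Brundan, C.~Stroppel. Semi-infinite highest weight categories. \textit{Mem.\ Amer.\ Math.\ Soc.} \textbf{293} (2024).

\bibitem[Co1]{Cou1} K.~Coulembier. Tannakian categories in positive characteristic. arXiv:1812.02452.

\bibitem[Co2]{Cou2} K.~Coulembier. Monoidal abelian envelopes. \textit{Compos.\ Math.} \textbf{157} (2021).

\bibitem[CEO]{CEO} K.~Coulembier, P.~Etingof, V.~Ostrik. On Frobenius exact symmetric tensor categories. arXiv:2107.02372.

\bibitem[CF]{CF} K.~Coulembier, J.~Flake. The Benson--Etingof--Ostrik conjecture for finite tensor categories. arXiv:2610.04096.

\bibitem[CS]{CS} K.~Coulembier, A.~Snowden. The second Delannoy category. arXiv:2601.15574.

\bibitem[Del]{Deligne} P.~Deligne. Cat\'egories tensorielles. \textit{Mosc.\ Math.\ J.} \textbf{2} (2002).

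\bibitem[Don]{Donkin} S.~Donkin. On Schur algebras and related algebras, I. \textit{J.\ Algebra} \textbf{104} (1986).

\bibitem[EO]{EO} P.~Etingof, V.~Ostrik. On the Frobenius functor for symmetric tensor categories in positive characteristic. arXiv:1912.12947.

\bibitem[FG]{FG} J.~Flake, J.~Gruber. Monoidal Ringel duality and monoidal highest weight envelopes. arXiv:2512.19558.

\bibitem[FS]{FS} E.~Friedlander, A.~Suslin. Cohomology of finite group schemes over a field. \textit{Invent.\ Math.} \textbf{127} (1997).

\bibitem[Har]{Harman} N.~Harman. Stability and periodicity in the modular representation theory of symmetric groups. arXiv:1509.06414.

\bibitem[HS1]{repst} N.~Harman, A.~Snowden. Oligomorphic groups and tensor categories. arXiv:2204.04526. Numbering as cited in \cite{discrete}.

\bibitem[HS2]{discrete} N.~Harman, A.~Snowden. Discrete pre-Tannakian categories. arXiv:2304.05375.

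\bibitem[HSS]{line} N.~Harman, A.~Snowden, N.~Snyder. The Delannoy category. \textit{Duke Math.\ J.} \textbf{173} (2024). arXiv:2211.15392.

\bibitem[Hru]{Hrushovski} E.~Hrushovski. A new strongly minimal set. \textit{Ann.\ Pure Appl.\ Logic} \textbf{62} (1993).

\bibitem[Lur]{Lurie} J.~Lurie. \textit{Higher Algebra}. 2017.

\bibitem[Mor]{Mori} M.~Mori. On representation categories of wreath products in non-integral rank. \textit{Adv.\ Math.} \textbf{231} (2012).

\bibitem[Nak]{Nakaoka} M.~Nakaoka. Decomposition theorem for homology groups of symmetric groups. \textit{Ann.\ of Math.} \textbf{71} (1960).

\bibitem[NS]{NS} T.~Nikolaus, P.~Scholze. On topological cyclic homology. \textit{Acta Math.} \textbf{221} (2018).

\bibitem[OAI]{OAI} OpenAI. Fiber functors for finite symmetric tensor categories in positive characteristic. Preprint, 2026. \texttt{github.com/openai/math}.

\bibitem[Ost]{Ostrik} V.~Ostrik. On symmetric fusion categories in positive characteristic. \textit{Selecta Math.} \textbf{26} (2020).

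\bibitem[SS]{SS} S.~Sam, A.~Snowden. The representation theory of Brauer categories I: triangular categories. \textit{Appl.\ Categ.\ Structures} \textbf{30} (2022).

\end{thebibliography}

\end{document}
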